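\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand\C{\mathbb{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\tX{\widetilde{X}}
\newcommand\db{\bar\partial}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title{Cotangent dimensions and universal covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact manifold covered by a bounded domain of $\C^n$ has big cotangent bundle, as do the smooth models of all its subvarieties. More generally, if the universal cover of a projective manifold $X$ has an equivariant, generically immersive, holomorphic map to a bounded domain, then $\Omega^p_X$ is big for $1\le p\le \dim X$. The proof rests on an integral identity valid for every Finsler metric.

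At the opposite extreme, we show that the numerical cotangent dimension of any projective manifold satisfies $\nu_1^*(X)\geq \gamma d(X)-\dim X$, and that equality forces $\pi_1(X)$ to be virtually abelian, with $\nu_1^*(X)=\kappa_1^*(X)=q'(X)-\dim X$. Here $\gamma d(X)$ is the dimension of the Shafarevich variety and $q'(X)$ the maximal irregularity of a finite \'etale cover. Campana's conjectural equality $\nu_1^*=\kappa_1^*$ thus holds in both situations. The fundamental group is never assumed to be linear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: The two extreme cases.}

Let $X$ be a connected complex projective manifold of dimension $n$, with universal cover $\tX$. If $E$ is a vector bundle on $X$, let $\mathbb P(E)$ be its bundle of hyperplanes and $L_E:=\mathcal O_{\mathbb P(E)}(1)$. We call $E$ nef, or big, when $L_E$ is. For $A$ ample, $E$ is big if and only if $\Sym^mE\otimes A^{-1}$ has a nonzero section for some $m>0$.

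For a line bundle $L$, let $\nu(L)$ be the least integer $k$ such that $h^0(mL+D)=O(m^k)$ for every effective $D$. Write $\nu^*$ and $\kappa^*$ for $\nu$ and the Iitaka dimension, with the value $-\infty$ replaced by $-1$. Following Sakai \cite{Sak} and Campana \cite{Ca24}, put:
$$\kappa_1^*(X):=\kappa^*(L_{\Omega^1_X})-(n-1),\qquad \nu_1^*(X):=\nu^*(L_{\Omega^1_X})-(n-1).$$
Then $-n\le\kappa_1^*(X)\le\nu_1^*(X)\le n$, and $\kappa_1^*(X)=n$ means that $\Omega^1_X$ is big. Neither number changes under birational maps or finite \'etale covers.

In \cite{Ca24}, Campana conjectures that $\nu_1^*=\kappa_1^*$, and similarly for every $\Omega^p_X$. For `special' $X$, he predicts the common value $q'(X)-n$, where $q'(X)$ is the supremum of the irregularities of the finite \'etale covers of $X$.

Behind these conjectures lies the problem of reading the cotangent dimensions from the universal cover. Its simplest form is Esnault's question: if $\pi_1(X)$ is infinite, is $\kappa_1^*(X)>-n$? Brunebarbe, Klingler and Totaro \cite{BKT} answered positively when $\pi_1(X)$ has a linear representation with infinite image. The recent examples of Hu and Wu \cite{HW} show that such a representation need not exist.

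We do not settle Esnault's question. We treat the two ends of the range of $\nu_1^*$, by methods which use no linear representation.

\smallskip

{\bf 1. Bounded domains.} (\S\ref{Sid}, \S\ref{Sbd})

Let $\mathbb D$ be the unit disc. The Carath\'eodory metric of a complex manifold $\cD$ is defined, for $v\in T_{\cD,z}$, by:
$$F(v):=\sup\Big\{\frac{|df(v)|}{1-|f(z)|^2}\ :\ f:\cD\to\mathbb D\ \text{holomorphic}\Big\}.$$
It is invariant under $\Aut(\cD)$, and continuous by Montel's theorem. We say that $\cD$ is `Carath\'eodory hyperbolic' if $F(v)>0$ whenever $v\neq0$.

\begin{theorem}\label{Tbig}
Let $\cD$ be a bounded domain in some $\C^N$, let $\rho:\pi_1(X)\to\Aut(\cD)$ be any homomorphism, and let $\Phi:\tX\to\cD$ be a $\rho$-equivariant holomorphic map of generic rank $r>0$. Then:

1. $\nu_1^*(X)\geq 2r-n$.

2. If $r=n$, then $\Omega^p_X$ is big for $1\le p\le n$. In particular, $\kappa_1^*(X)=\nu_1^*(X)=n$.

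The same holds for any Carath\'eodory hyperbolic manifold $\cD$ which carries a $\rho$-invariant K\"ahler form $\omega$.
\end{theorem}

The last sentence contains the case of bounded domains, by taking for $\omega$ the Bergman form. The image of $\rho$ may be non-discrete. The bound in Claim 1 is attained by the product of $\mathbb P^{n-r}$ with $r$ curves of genus at least $2$.

\begin{corollary}\label{Cbd}
Let $X$ be a compact complex manifold covered by a bounded domain.

1. Every smooth model of a positive-dimensional subvariety of $X$ has big cotangent bundle. This applies in particular to $X$.

2. Every smooth compact surface in $X$ has $c_1^2>c_2$.
\end{corollary}

For symmetric domains, bigness follows from \cite{BKT}, whose criterion requires a K\"ahler metric of nonpositive bisectional curvature. No such metric is known on a general bounded domain. For arbitrary bounded domains, Kratz \cite{Kr} showed that $\Omega^1_X$ is nef, and Boucksom and Diverio \cite{BD} that all subvarieties of $X$ are of general type; see also Kikuta \cite{Ki}. These two properties do not imply bigness: a smooth ample divisor in a simple Abelian threefold has both, and $c_1^2=c_2$.

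\smallskip

{\bf 2. The least possible numerical dimension.} (\S\ref{Sdoub}, \S\ref{Seq})

By \cite{Ca94} and \cite{Ko}, $X$ has an almost holomorphic fibration, its $\Gamma$-reduction, with the following property. An irreducible subvariety through a very general point lies in a fibre if and only if the fundamental group of its normalisation has finite image in $\pi_1(X)$. Let $\gamma d(X)$ be the dimension of the base. It vanishes exactly when $\pi_1(X)$ is finite.

\begin{theorem}\label{Tmin}
Every projective manifold satisfies $\nu_1^*(X)\geq\gamma d(X)-n$. If equality holds, then $\pi_1(X)$ is virtually abelian, of rank $2\gamma d(X)$, and:
$$\nu_1^*(X)=\kappa_1^*(X)=q'(X)-n.$$
\end{theorem}

\begin{corollary}\label{Cmin}
1. If $\gamma d(X)=n$ and $\pi_1(X)$ is not virtually abelian, then $\nu_1^*(X)\geq1$.

2. Assume that the Albanese maps of all finite \'etale covers of $X$ are onto, as happens when $X$ is special. If $\nu_1^*(X)=q'(X)-n$, then $\pi_1(X)$ is virtually abelian.
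\end{corollary}

Claim 1 is immediate. In Claim 2, the first hypothesis gives $q'(X)\le\gamma d(X)$, so that we are in the equality case.

\begin{remark}\rm
The formula $\nu_1^*=q'-n$ is established in \cite{Ca24} for smooth models of projective klt varieties with $c_1=0$. Corollary \ref{Cmin} then shows that their fundamental groups are virtually abelian. This conclusion is not new: it is a case of the abelianity theorem of \cite{OAI}, which we do not use.
\end{remark}

\subsection{The methods, and their origins.}

The Carath\'eodory metric is plurisubharmonic, and its holomorphic sectional curvature is negative (\cite{Wo}). At a given tangent vector, this yields strict positivity of $L_{\Omega^1_X}$ only in the direction of one linear form $\lambda$, the differential of an extremal function. The main point of the present text is that this single direction suffices. Proposition \ref{Pid} shows that a certain integral, linear in $\lambda$, is an intersection number. The Cauchy-Schwarz inequality then raises the numerical dimension by one at each step.

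For Theorem \ref{Tmin}, we construct large finite subsets $S\subset\pi_1(X)$ such that $|S^{-1}S|$ is bounded by a number of twisted symmetric differentials. In the equality case these sets have small doubling, and the theorem of Breuillard, Green and Tao \cite{BGT} applies. Counting $L^2$ sections on a covering by their expansions along a compact submanifold is due to Napier and Ramachandran \cite{NR}. The covering $(\tX\times\tX)/\pi_1(X)$ with its compact diagonal also appears, for another purpose, in \cite{OAI}.

\section{An integral identity for Finsler metrics.}\label{Sid}

Let $\cD,\omega,\rho,\Phi,r$ be as in Theorem \ref{Tbig}. Hyperbolicity plays no role in this section.

\subsection{Notation.}

The bundle $\Phi^*T_\cD$ descends to $X$. So does the closed semipositive form $\Phi^*\omega$, which we still denote by $\omega$. After blowing $X$ up so as to resolve the Gauss map, we may assume that $d\Phi$ takes its values in a rank $r$ subbundle $T\subset\Phi^*T_\cD$. Its dual $E:=T^*$ injects, as a sheaf, in $\Omega^1_X$.

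Let $\pi:W\to X$ be the total space of $T$ minus the zero section. Then $P:=W/\C^*=\mathbb P(E)$ has dimension $n+r-1$. Put $L:=L_E$. We omit pullbacks from the notation.

\begin{definition}
A `Finsler weight' is a smooth function $\varphi:W\to\mathbb R$ such that $\varphi(tv)=\varphi(v)+\log|t|^2$ for $t\in\C^*$.
\end{definition}

The form $\theta:=i\partial\db\varphi$ then descends to $P$, where it represents $2\pi c_1(L)$.

Consider the endomorphism of $T_W$ which sends $\xi$ to $d\Phi(\pi_*\xi)\in T$, seen as a vertical vector. It is holomorphic, of square zero. Let $J$ be its transpose on $(1,0)$-forms, extended to all forms as a derivation of degree zero which kills functions and $(0,1)$-forms.\footnote{When $T=T_X$, this is the vertical endomorphism of Lagrangian mechanics, and $\lambda$ below is the Poincar\'e-Cartan form of $\varphi$.} It has the following properties:

$\bullet$ $J$ commutes with $\db$, and kills the forms coming from $X$.

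$\bullet$ $J$ kills the forms of top degree, on which it acts by its trace.

$\bullet$ If $z^a$ are local coordinates on $\cD$ and $v^a$ the associated linear coordinates on $T_\cD$, all seen as functions on $W$, then $J(dv^a)=dz^a$.

Write $\omega=i\sum g_{a\bar b}\,dz^a\wedge d\bar z^b$ and $|v|_\omega^2=\sum g_{a\bar b}\,v^a\bar v^b$. We define two $(1,0)$-forms on $W$:
$$\lambda:=J\partial\varphi,\qquad \beta:=\sum g_{a\bar b}\,\bar v^b\,dz^a.$$
Both vanish on vertical vectors. The dilation $v\mapsto tv$ multiplies $\lambda$ by $t^{-1}$ and $\bar\beta$ by $t$. Hence $i\lambda\wedge\bar\beta$ descends to $P$.

\subsection{The identity.}

\begin{proposition}\label{Pid}
Let $k,l\geq0$ with $k+l=n+r-2$, and let $\Xi$ be a smooth closed $(l,l)$-form on $X$. For every Finsler weight:
$$\int_P i\lambda\wedge\bar\beta\wedge\theta^k\wedge\Xi=\frac1{k+1}\int_P\omega\wedge\theta^k\wedge\Xi.$$
In particular, the left-hand side does not depend on the weight.
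\end{proposition}

\begin{proof}
Put $\mu:=i\bar\beta=i\sum g_{a\bar b}\,v^a\,d\bar z^b$. As $\omega$ is closed, $\db\mu=0$. Thus $\omega':=d\mu=\partial\mu$ is a closed $(1,1)$-form on $W$. It is the sum of $i\sum g_{a\bar b}\,dv^a\wedge d\bar z^b$ and of terms in $dz^c\wedge d\bar z^b$, so that $J\omega'=\omega$.

Choose a smooth function $\chi$ on $\mathbb R$, with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\geq1$. Let:
$$\psi:=\chi(\varphi),\qquad\hat\theta:=i\partial\db\psi=-i\db\partial\psi,\qquad\hat\lambda:=J\partial\psi.$$
Then $J\hat\theta=-i\db\hat\lambda$. The form $\omega'\wedge\hat\theta^{k+1}\wedge\Xi$ has top degree on $W$. Applying $J$ to it, we get:
$$0=\omega\wedge\hat\theta^{k+1}\wedge\Xi-i(k+1)\,\omega'\wedge\db\hat\lambda\wedge\hat\theta^k\wedge\Xi.$$
For reasons of bidegree, $\db\hat\lambda$ may be replaced here by $d\hat\lambda$. The equation thus says that the form
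$$\big(\partial\psi\wedge\omega+(k+1)\,\hat\lambda\wedge\omega'\big)\wedge\hat\theta^k\wedge\Xi$$
is closed. This form vanishes where $\varphi\le-1$. By Stokes' theorem, its integral over the circle bundle $\Sigma:=\{\varphi=2\}\to P$ is zero:
\begin{equation}\label{Estokes}
\int_\Sigma\big(\partial\varphi\wedge\omega+(k+1)\,\lambda\wedge\omega'\big)\wedge\theta^k\wedge\Xi=0.
\end{equation}

The integrand is invariant under the circle action. Its integral along the fibres of $\Sigma\to P$ is therefore $2\pi$ times its contraction with the generator $R$ of this action. The contraction with $R$ kills $\lambda,\omega,\theta$ and $\Xi$, while $\iota_R\partial\varphi=i$ and $\iota_R\omega'=i\mu$. So (\ref{Estokes}) becomes:
$$\int_P\big(\omega-(k+1)\,\lambda\wedge\mu\big)\wedge\theta^k\wedge\Xi=0,$$
which is the claim.
\end{proof}

\section{Maps to bounded domains.}\label{Sbd}

We keep the preceding notation. The Carath\'eodory metric of $\cD$ induces a continuous positive function $F$ on $W$. Since $P$ is compact, we may rescale $\omega$ so that $|v|_\omega\le F(v)$ on $W$. By the Cauchy-Schwarz inequality, we then have:
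\begin{equation}\label{Ebeta}
F^{-2}\,i\beta\wedge\bar\beta\le\omega.
\end{equation}
We also fix a K\"ahler form $\omega_X$ on $X$, in the class of an ample line bundle.

\subsection{Smoothing the Carath\'eodory metric.}

\begin{lemma}\label{Lsmooth}
There is a constant $C$ such that, for every $\delta>0$, some Finsler weight satisfies:
$$\theta+C\delta\,\omega_X\geq 2e^{-3\delta}F^2\,i\lambda\wedge\bar\lambda.$$
In particular, $L$ is nef.
\end{lemma}

\begin{proof}
We use Richberg's gluing. Cover $X$ by finitely many balls $B_\alpha$, each relatively compact in a simply connected chart, and fix a lifting of each to $\tX$. Choose smooth functions $0\le\chi_\alpha\le1$, compactly supported in $B_\alpha$, with $\max_\alpha\chi_\alpha=1$ on $X$.

Any holomorphic $f:\cD\to\mathbb D$ defines over $B_\alpha$ the function:
$$\varphi_f(v):=\log|df(v)|^2-2\log(1-|f|^2)\le\log F(v)^2.$$
Where it is finite, we have $\lambda_f:=J\partial\varphi_f=df/df(v)$, and so:
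\begin{equation}\label{Ef}
i\partial\db\varphi_f=\frac{2\,i\,df\wedge d\bar f}{(1-|f|^2)^2}=2e^{\varphi_f}\,i\lambda_f\wedge\bar\lambda_f.
\end{equation}
By continuity of $F$ and compactness, we can select for each $\alpha$ finitely many $f$ such that $\max_f\varphi_f\geq\log F^2-\delta$ over $B_\alpha$.

Let $M$ be the regularised maximum of \cite[I.5.18]{De}, with all parameters equal to $\delta$. It is smooth and convex, and its partial derivatives are nonnegative, with sum $1$. An argument smaller than the maximum by more than $2\delta$ can be deleted without changing $M$; we call the other arguments `active'. Over $x\in X$, define:
$$\varphi:=M\big((\varphi_f+4\delta\chi_\alpha)_{\alpha,f}\big),$$
where $\alpha$ runs over the indices with $x\in B_\alpha$, and $f$ over the functions selected for $\alpha$.

The largest argument is at least $\log F^2+3\delta$. An active argument therefore has $\chi_\alpha(x)>0$ and $\varphi_f\geq\log F^2-3\delta$. Hence $\varphi$ is smooth, and is a Finsler weight.

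Let $t_{\alpha,f}$ be the partial derivatives of $M$. Since $J\partial\chi_\alpha=0$, we have $\lambda=\sum t_{\alpha,f}\lambda_f$. The convexity of $M$ and (\ref{Ef}) give:
$$\theta\geq 2e^{-3\delta}F^2\sum t_{\alpha,f}\,i\lambda_f\wedge\bar\lambda_f-C\delta\,\omega_X,$$
where $C$ depends only on the $\chi_\alpha$. The sum is at least $i\lambda\wedge\bar\lambda$, by convexity of the square.
\end{proof}

\subsection{Proof of Theorem \ref{Tbig}.}

For $r-1\le k\le 2r-1$, consider the intersection numbers:
$$I_k:=\int_P\theta^k\wedge\omega^{2r-1-k}\wedge\omega_X^{n-r}.$$
Since $\omega$ is semipositive of generic rank $r$, the first of them is positive:
$$I_{r-1}=(2\pi)^{r-1}\int_X\omega^r\wedge\omega_X^{n-r}>0.$$

\begin{lemma}\label{Lstep}
If $r-1\le k\le 2r-2$ and $I_k>0$, then $I_{k+1}\geq\dfrac{2}{(k+1)^2}\,I_k$.
\end{lemma}

\begin{proof}
Take the weight of Lemma \ref{Lsmooth}, and put:
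$$\theta_\delta:=\theta+C\delta\,\omega_X,\qquad Q:=\theta_\delta^k\wedge\omega^{2r-2-k}\wedge\omega_X^{n-r}.$$
The form $Q$ is a product of $\dim P-1$ semipositive $(1,1)$-forms. The Cauchy-Schwarz inequality, Lemma \ref{Lsmooth} and (\ref{Ebeta}) give:
\begin{align*}
\Big|\int_Pi\lambda\wedge\bar\beta\wedge Q\Big|^2&\le\int_PF^2\,i\lambda\wedge\bar\lambda\wedge Q\ \cdot\int_PF^{-2}\,i\beta\wedge\bar\beta\wedge Q\\
&\le\frac{e^{3\delta}}2\int_P\theta_\delta\wedge Q\ \cdot\int_P\omega\wedge Q.
\end{align*}
The last two integrals are intersection numbers, which tend to $I_{k+1}$ and $I_k$ as $\delta\to0$.

On the left, expand $\theta_\delta^k$ by the binomial formula, and apply Proposition \ref{Pid} to each term. The integral is then a polynomial in $\delta$, with coefficients independent of the weight, and with constant term $I_k/(k+1)$. In the limit, $I_k^2/(k+1)^2\le\frac12I_{k+1}I_k$.
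\end{proof}

By induction, $I_{2r-1}>0$. We can now prove the two claims.

\smallskip

{\bf Claim 1.} The line bundle $L$ is nef, and $L^{2r-1}$ is not numerically zero. For nef line bundles, the numerical dimension defined by intersection numbers agrees with the one defined by sections (\cite[V.2.7]{Nak}). So, for $A$ sufficiently ample on $X$:
$$\limsup_m\ m^{-(2r-1)}\,h^0(X,\Sym^mE\otimes A)>0.$$
Since $\Sym^mE\subset\Sym^m\Omega^1_X$, we get $\nu_1^*(X)\geq(2r-1)-(n-1)=2r-n$.

\smallskip

{\bf Claim 2.} If $r=n$, then $L$ is nef with $L^{2n-1}>0$, and so $E$ is nef and big. Fix $A$ very ample, and a nonzero section $s$ of $\Sym^mE\otimes A^{-1}$.

The bundle $\wedge^{p-1}E$ is nef. By Griffiths' vanishing theorem and Castelnuovo-Mumford regularity (see \cite{Laz}), there is an integer $a\geq 0$ such that $\Sym^j(\wedge^{p-1}E)\otimes A^a$ is globally generated for all $j$. Take $j:=(a+1)m$, and consider the pairing:
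$$\Sym^jE\otimes\Sym^j(\wedge^{p-1}E)\to\Sym^j(\wedge^pE),\qquad e^j\otimes w^j\mapsto(e\wedge w)^j.$$
On each fibre it is nonzero and $GL(E_x)$-equivariant. As $\Sym^jE_x$ is irreducible, its left kernel is zero.

Pairing $s^{a+1}$ with a suitable global section, we thus obtain a nonzero section of $\Sym^j(\wedge^pE)\otimes A^{-1}$, hence of $\Sym^j\Omega^p_X\otimes A^{-1}$. So $\Omega^p_X$ is big. This property does not depend on the smooth model of $X$. \qed

\subsection{Compact quotients.}

\begin{proof}[Proof of Corollary \ref{Cbd}]
The Bergman kernel of the covering domain $\cD$ makes $K_X$ positive, so $X$ is projective. Let $Y$ be a projective resolution of a subvariety of $X$. The map $Y\to X$ lifts to an equivariant map $\widetilde Y\to\cD$ of generic rank $\dim Y$, and Theorem \ref{Tbig} gives Claim 1. If $Y\subset X$ is a smooth surface, then $E=\Omega^1_Y$, and $c_1^2(Y)-c_2(Y)=L^3>0$.
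\end{proof}

\begin{remark}\rm
The proof is effective. Suppose that $\tX$ is Carath\'eodory hyperbolic, and let $\omega$ be any K\"ahler form on $X$ with $|v|_\omega\le F(v)$. Taking $\cD=\tX$ in Lemma \ref{Lstep}, we get:
$$\big(L_{\Omega^1_X}\big)^{2n-1}\ \geq\ \frac1{\pi^n}\Big(\frac{(n-1)!}{(2n-1)!}\Big)^2\int_X\omega^n.$$
For curves, equality holds when $|v|_\omega=F(v)$.
\end{remark}

\section{Symmetric differentials and product sets.}\label{Sdoub}

Let now $X$ be any projective manifold with $\Gamma:=\pi_1(X)$ infinite, so that $g:=\gamma d(X)>0$. The purpose of this section is to establish:

\begin{proposition}\label{Pdoub}
There are a very ample line bundle $A$ on $X$, constants $c,C>0$, and finite sets $S_1\subset S_2\subset\cdots$ with union $\Gamma$, such that, for all large $m$:
$$c\,m^g\le|S_m|\le|S_m^{-1}S_m|\le C\sum_{j<2m}h^0(X,\Sym^j\Omega^1_X\otimes A^2).$$
\end{proposition}

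Below, $c$ and $C$ denote positive constants independent of $m$, whose values may change from line to line.

\subsection{Construction of the sets.}

Let $o\in\tX$ lie over a very general point $x\in X$. Let $Y\ni x$ be a smooth complete intersection of dimension $g$, transverse at $x$ to the fibre of the $\Gamma$-reduction. Let $M$ be the component through $o$ of the inverse image of $Y$ in $\tX$.

An irreducible compact analytic subset of $\tX$ through $o$ projects into the fibre through $x$. Hence {\it no irreducible compact analytic subset of $M$ of positive dimension contains $o$}. In particular, $M$ is not compact.

The `Bergman function' of a Hilbert space of holomorphic sections is $\sum|s_i|^2$, for any orthonormal basis $(s_i)$. Its value at $z$ is the maximum of $|s(z)|^2$ on the unit ball.

Choose $A$ very ample, with a metric of positive curvature $\omega_A$. All metrics and volumes are those induced by $\omega_A$. After replacing $A$ by a power, we may assume:

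\smallskip

{\bf (B)} The space of $L^2$ holomorphic sections of $A\boxtimes A$ on any covering of $X\times X$, and that of $A$ on $M$, have Bergman functions bounded above and below by positive constants.

\smallskip

The upper bound is the mean value inequality, and holds for any line bundle coming from the base. The lower bound is the usual construction of peak sections by $L^2$ estimates, which is uniform because the base is compact.

Let $H^\infty$ be the Banach space of bounded holomorphic sections of $A$ on $\tX$, and $H^\infty_m$ the subspace of those vanishing to order at least $m$ at $o$. Let $\varepsilon\in(0,1)$ be a small constant, to be fixed in Lemma \ref{LU}. Choose a compact set $K\subset\tX$ with $\Gamma K=\tX$, and define:
\begin{align*}
V_m&:=\{y\in\tX\ :\ |s(y)|\le\varepsilon\|s\|_\infty\text{ for all }s\in H^\infty_m\},\\
S_m&:=\{\gamma\in\Gamma\ :\ \gamma K\cap V_m\neq\emptyset\}.
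\end{align*}
These sets increase with $m$. By Montel's theorem and the identity principle, every point of $\tX$ lies in some $V_m$. The union of the $S_m$ is thus $\Gamma$.

\subsection{The upper bound.}

Let $Z:=(\tX\times\tX)/\Gamma$, for the diagonal action. This is a covering of $X\times X$, in which the diagonal of $\tX$ becomes a compact submanifold $\Delta\cong X$, with conormal bundle $\Omega^1_X$.

Let $\cH$ be the space of $L^2$ holomorphic sections of $A\boxtimes A$ on $Z$, and $\cH_m$ the closed subspace of those vanishing to order at least $m$ along $\Delta$. Taking leading terms embeds $\cH_j/\cH_{j+1}$ in $H^0(X,\Sym^j\Omega^1_X\otimes A^2)$. Therefore:
\begin{equation}\label{EN}
\dim\cH_m^\perp\le N(m):=\sum_{j<m}h^0(X,\Sym^j\Omega^1_X\otimes A^2).
\end{equation}
Let $Z_\gamma\subset Z$ be the image of $K\times\gamma K$, and put:
$$U_m:=\{z\in Z\ :\ |s(z)|\le3\varepsilon\|s\|_\infty\text{ for all }s\in\cH_m\}.$$

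\begin{lemma}\label{LU}
If $\varepsilon$ is small enough, then for every $m$ there are at most $C\,N(m)$ elements $\gamma$ such that $Z_\gamma$ meets $U_m$.
\end{lemma}

\begin{proof}
By {\bf (B)}, $\|s\|_\infty\le C\|s\|_{L^2}$ on $\cH$. The Bergman function of $\cH_m$ is thus at most $C\varepsilon^2$ on $U_m$. By {\bf (B)} again, if $\varepsilon$ is small, the Bergman function $b$ of $\cH_m^\perp$ is at least $c$ on $U_m$.

The mean value inequality then gives $\int_{B(z,1)}b\geq c$ for $z\in U_m$. On the other hand, $\int_Zb\le N(m)$ by (\ref{EN}). So a $2$-separated subset of $U_m$ has at most $C\,N(m)$ points, and $U_m$ is covered by $C\,N(m)$ balls of radius $2$.

If the ball centred at the class of $(y,y')$ meets $Z_\gamma$, there is $\sigma\in\Gamma$ such that $\sigma K$ is within distance $2$ of $y$, and $\sigma\gamma K$ is within distance $2$ of $y'$. This leaves a bounded number of possibilities for $\sigma$ and $\sigma\gamma$, hence for $\gamma$.
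\end{proof}

The next lemma is an elementary form of the product property of extremal functions.

\begin{lemma}\label{Lprod}
The image of $V_m\times V_m$ in $Z$ is contained in $U_{2m}$.
\end{lemma}

\begin{proof}
Let $y,y'\in V_m$. Identify the fibre of $A$ at $y$ with $\C$ isometrically. The evaluation $\mathrm{ev}_y$ has norm at most $\varepsilon$ on $H^\infty_m$. By the Hahn-Banach theorem, we can write $\mathrm{ev}_y=e+\ell$ on $H^\infty$, where $\|e\|\le\varepsilon$ and $\ell$ vanishes on $H^\infty_m$. Then $\|\ell\|\le2$, and $\ell$ is a linear combination of derivatives at $o$ of order less than $m$.

Let $s\in\cH_{2m}$, lifted to $\tX\times\tX$. It vanishes to order at least $2m$ at $(o,o)$. So $t(w):=\ell(s(\cdot,w))$ defines an element of $H^\infty_m$, with $\|t\|_\infty\le2\|s\|_\infty$. Since $y'\in V_m$, we get:
$$|s(y,y')|\le|e(s(\cdot,y'))|+|t(y')|\le3\varepsilon\|s\|_\infty.\qedhere$$
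\end{proof}

If $\gamma,\gamma'\in S_m$, Lemma \ref{Lprod} shows that $Z_{\gamma^{-1}\gamma'}$ meets $U_{2m}$. Lemma \ref{LU} now gives the upper bound $|S_m^{-1}S_m|\le C\,N(2m)$. In particular, $S_m$ is finite and $V_m$ is compact.

\subsection{The lower bound.}

Let $H$ be the space of $L^2$ holomorphic sections of $K_M\otimes A^2$ on the complete K\"ahler manifold $M$. Let $H_k$ be the subspace of those vanishing to order at least $k$ at $o$. We use the following form of the $L^2$ estimates (\cite[Th\'eor\`eme 5.1]{De82}).

\smallskip

{\bf (H)} Let $\phi\not\equiv-\infty$ be quasi-plurisubharmonic on $M$, with $\omega_A+i\partial\db\phi\geq0$. If $f$ is a $\db$-closed $(0,1)$-form with values in $K_M\otimes A^2$, and $\int|f|^2e^{-\phi}<\infty$, then $f=\db w$ with $\int|w|^2e^{-\phi}\le\int|f|^2e^{-\phi}$.

\smallskip

Recall also that if $\phi\le m\log|z|^2+O(1)$ in coordinates centred at $o$, a germ of holomorphic section $w$ with $\int|w|^2e^{-\phi}<\infty$ vanishes to order at least $m-g+1$ at $o$.

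Statements like the next one go back to Koll\'ar and Takayama (see \cite{Tak}). We include the short proof.

\begin{lemma}\label{Ljets}
Every jet at $o$ is the jet of an element of $H$. Thus $\dim H_k^\perp=\binom{k-1+g}{g}$.
\end{lemma}

\begin{proof}
Let $b$ be the Bergman function of the space of $L^2$ holomorphic sections of $A$ on $M$ which vanish to order at least $m$ at $o$. This space has finite codimension, and $L^2$ holomorphic sections tend to $0$ at infinity. By {\bf (B)}, the analytic set $\{b=0\}$ is therefore compact. So $o$ is an isolated point of it.

Take a local holomorphic section $u$ of $K_M\otimes A^2$ near $o$, and a cutoff function $\chi$ with small support, equal to $1$ near $o$. Apply {\bf (H)} to $f=\db(\chi u)$ and $\phi=\log b$. As $\phi$ is bounded above, $\chi u-w$ lies in $H$. It has the same $(m-g)$-jet at $o$ as $u$, and $m$ is arbitrary.
\end{proof}

\begin{lemma}\label{Llow}
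For $m\geq g$, we have $\binom mg\le C\,|S_m|$.
\end{lemma}

\begin{proof}
We use the concentration operator of Landau \cite{La}. Let $N\subset M$ be the set of points at distance at most $1$ from $V_m$, in $\tX$. Its volume is at most $C|S_m|$.

The Hermitian form $s\mapsto\int_N|s|^2$ defines a nonnegative operator on $H$. Its trace is the integral over $N$ of the Bergman function of $H$, and so is at most $C|S_m|$. For $\tau>0$, let $H'\subset H$ be the closed span of the eigenvectors with eigenvalue at most $\tau$. Then:
\begin{equation}\label{Econc}
\operatorname{codim}H'\le C\tau^{-1}|S_m|,\qquad\int_N|s|^2\le\tau\|s\|^2\quad\text{for }s\in H'.
\end{equation}

Consider on $M$ the function:
$$\phi:=\log\sup\{|t|^2\ :\ t\in H^\infty_m,\ \|t\|_\infty\le1\}.$$
By Montel's theorem, $e^\phi$ is continuous, and so $\omega_A+i\partial\db\phi\geq0$. We have $\phi\le0$ everywhere, and $\phi\le m\log|z|^2+O(1)$ near $o$, by the Schwarz lemma. Finally, $\phi\geq\log\varepsilon^2$ on the nonempty set $M\setminus V_m$.

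Let $0\le\chi\le1$ be a $2$-Lipschitz function on $M$, equal to $0$ near $V_m\cap M$, and to $1$ outside $N$. For $s\in H'$, {\bf (H)} and (\ref{Econc}) give a solution of $\db w=\db(\chi s)$ with:
$$\|w\|^2\le\int|w|^2e^{-\phi}\le C\varepsilon^{-2}\tau\,\|s\|^2.$$
Since $o\in V_m$, the holomorphic section $s':=\chi s-w$ equals $-w$ near $o$. Hence $s'\in H_{m-g+1}$. Moreover:
$$\|s-s'\|\le\|(1-\chi)s\|+\|w\|\le(1+C\varepsilon^{-1})\sqrt\tau\,\|s\|.$$

Fix $\tau$, independently of $m$, so that the last constant is less than $1$. No nonzero element of $H'$ is then orthogonal to $H_{m-g+1}$. Therefore $\dim H_{m-g+1}^\perp\le\operatorname{codim}H'$. We conclude by Lemma \ref{Ljets} and (\ref{Econc}).
\end{proof}

This completes the proof of Proposition \ref{Pdoub}.

\section{The equality case.}\label{Seq}

We prove Theorem \ref{Tmin}. If $\pi_1(X)$ is finite, then $\gamma d(X)=q'(X)=0$, and the statement is clear. We thus keep the assumptions and notation of \S\ref{Sdoub}.

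Put $d:=\nu_1^*(X)+n$. The dimension $h^0(X,\Sym^j\Omega^1_X\otimes A^2)$ is $O(j^{d-1})$ if $d\geq1$, and vanishes for large $j$ if $d=0$. In both cases, Proposition \ref{Pdoub} gives:
$$c\,m^g\le|S_m|\le|S_m^{-1}S_m|\le C\,m^d.$$
Hence $d\geq g$, which is the inequality of the theorem. From now on, we assume that $d=g$.

\subsection{The group is virtually nilpotent.}

The following statement combines \cite[Theorem 4.6]{Tao} and \cite[Theorem 1.6]{BGT}. The first covers $S^{-1}$ by boundedly many left translates of an approximate group, to which the second applies.

\begin{theorem}[Tao; Breuillard-Green-Tao]\label{TBGT}
For each $\Lambda\geq1$ there is an integer $R=R(\Lambda)$ with the following property. If $S$ is a finite nonempty subset of a group, and $|S^{-1}S|\le\Lambda|S|$, then $S^{-1}$ is covered by at most $R$ left cosets of a finite-by-nilpotent subgroup.
\end{theorem}

Since $d=g$, this applies to all the $S_m$ with $m$ large, with the same $\Lambda$. Fix a finite symmetric generating set of $\Gamma$, and take $m$ so large that $S_m^{-1}$ contains the ball of radius $R$.

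This ball meets at least $R+1$ left cosets of any subgroup of infinite index, because the graph of cosets is then infinite and connected. The subgroup given by Theorem \ref{TBGT} has therefore finite index. Being finitely generated and finite-by-nilpotent, it contains a torsion-free nilpotent subgroup of finite index.

\subsection{The group is virtually abelian.}

The numbers $\nu_1^*,\kappa_1^*,\gamma d,q'$ are unchanged by finite \'etale covers and blow-ups. We may thus assume that $\Gamma$ is torsion-free nilpotent. We may also assume that the Albanese map $a:X\to\Alb(X)$ lifts to a morphism $a':X\to B'$, where $B'$ is a smooth projective model of $B:=a(X)$.

We argue as in \cite{Ca95}. The map $a'$ is onto, and so is injective on rational cohomology. It is bijective on $H^1$, since all of $H^1(X,\mathbb Q)$ comes from $\Alb(X)$. By Stallings' theorem \cite{St}, a map which is bijective on $H^1(\cdot,\mathbb Q)$ and injective on $H^2(\cdot,\mathbb Q)$ induces an isomorphism between the Malcev completions of the fundamental groups.

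As $\Gamma$ embeds in its Malcev completion, the homomorphism $\Gamma\to\pi_1(B')$ is injective. The fundamental groups of the components of a general fibre of $a'$ thus have trivial image in $\Gamma$. Hence $g\le\dim B$.

Let $G$ be the Zariski closure of the image of $da:T_X\to\operatorname{Lie}\Alb(X)$. It is irreducible, and contains the tangent space of $B$ at a general point. Its dimension is the transcendence degree of the subalgebra of $\bigoplus_mH^0(X,\Sym^m\Omega^1_X)$ generated by the $1$-forms. We thus have:
$$g\le\dim B\le\dim G\le\kappa_1^*(X)+n\le\nu_1^*(X)+n=g.$$

All these numbers are equal. In particular, $\kappa_1^*(X)=\nu_1^*(X)$, and the general tangent space of $B$ is $G$, hence constant. So $B$ is a translate of a subtorus. Since it generates $\Alb(X)$, we get $B=\Alb(X)$.

Thus $\Gamma$ injects in $\pi_1(B')=\pi_1(\Alb(X))$. It is free abelian of rank $2q(X)=2g$, and so $q'(X)=g$. This proves Theorem \ref{Tmin}. \qed

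\section{Two questions.}

Proposition \ref{Pid} needs a closed form $\omega$, and Lemma \ref{Lstep} needs it to be dominated by the Carath\'eodory metric. We do not know how to produce such a form when this metric degenerates somewhere.

\begin{question}
Is $\Omega^1_X$ big as soon as the bounded holomorphic functions on $\tX$ give local coordinates at one point?
\end{question}

If $\Omega^1_X$ is not big, then $N(m)=O(m^{2n-1})$. When $\gamma d(X)=n$, Proposition \ref{Pdoub} thus shows that $\Omega^1_X$ is big as soon as $|S_m^{-1}S_m|/|S_m|^{2-1/n}$ is unbounded.

\begin{question}
Is this ratio unbounded when $\gamma d(X)=n$ and $\pi_1(X)$ has no infinite amenable normal subgroup?
\end{question}

\end{document}
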